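# Haas' theorem in higher dimensions, and a counterexample to the Renaudineau–Shaw conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertrand, Brugallé and Renaudineau proved that two patchworkings of a tropical curve induce the same involution on mod 2 homology exactly when they differ by an element of an explicit vector space. They deduced Haas' classification of maximal patchworked curves. We extend both results from plane curves to primitive patchworked hypersurfaces in smooth projective toric varieties, covering all even-dimensional hypersurfaces and all projective hypersurfaces of odd degree. The maximal sign distributions on a triangulation are the solutions of an explicit affine-linear system. When this system is solvable, its homogeneous part classifies the actions of complex conjugation. In the remaining cases we give a linear criterion for a hypersurface and its facet sections to be simultaneously maximal. We also disprove the Renaudineau–Shaw degeneration conjecture in every ambient dimension $n\ge4$.

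## 1. Introduction

### 1.1. Setting

All homology has coefficients in $\mathbb F=\mathbb Z/2$. Let $P\subset\mathbb R^n$, $n\ge2$, be a smooth lattice polytope with toric variety $Y$. Let $K$ be a unimodular triangulation of $P$, with vertex set $V=P\cap\mathbb Z^n$.

A sign distribution $\varepsilon\in\mathbb F^V$ defines, by combinatorial patchworking, a closed PL hypersurface $\mathbb RX_\varepsilon\subset\mathbb RY$. Its dual class $\omega\in H^1(\mathbb RY)$ does not depend on $\varepsilon$. If $K$ is regular (convex), Viro's theorem identifies $\mathbb RX_\varepsilon$, up to isotopy, with the real part of a nonsingular algebraic hypersurface.

Let $h^{p,q}$ be the Hodge numbers of a nonsingular hypersurface with Newton polytope $P$. We call $\varepsilon$ *maximal* if $\sum_q b_q(\mathbb RX_\varepsilon)=\sum_{p,q} h^{p,q}$. The complex hypersurface has torsion-free homology by the Lefschetz theorem, so for regular $K$ this means equality in the Smith–Thom inequality.

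### 1.2. Previous results

* For $n=2$, Haas [Ha] classified the maximal sign distributions. The main theorem of [BBR] says that two real structures above a trivalent graph act in the same way on $H_1$ if and only if they differ by an element of an explicit space $W$. It implies Haas' theorem. Its stated motivation is a generalisation to higher dimensions.
* Renaudineau and Shaw [RS] constructed a spectral sequence from tropical homology to $H_*(\mathbb RX_\varepsilon)$; see [BLR] for non-regular $K$. Maximality is equivalent to the vanishing of all its differentials. They conjectured that it always degenerates at the second page [RS, Conjecture 1.10].
* Chenal [C1] proved that this degeneration is equivalent to the injectivity of $H^q(\mathbb RY)\to H^q(\mathbb RX_\varepsilon)$ for $2q\le n-2$. He proved it for projective hypersurfaces of odd degree and for Viro's triangulations. He also suggested that injectivity always holds for $2q\le n-1$, which he calls the *real Lefschetz property*.
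* Chenal [C2] showed that the cycles attached to interior simplices span the vanishing tropical homology, and computed the first differential on them. He deduced the strongest extension of Haas' theorem known to me [C2, Theorem 5.8]. For $n\ge3$, the number $b_0$ attains its upper bound if and only if $K$ is "$\rho$-uniform", $\varepsilon$ satisfies certain linear equations, and $H_1(\mathbb RX_\varepsilon)\to H_1(\mathbb RY)$ is onto. That result concerns $b_0$, and its last condition is topological.

### 1.3. The module of a triangulation

Identify a simplex $\sigma$ with its vertex set, of cardinality $|\sigma|$. Write $\sigma u=\sigma\cup\{u\}$, and let $\operatorname{lk}\sigma$ be the set of vertices $u\notin\sigma$ with $\sigma u\in K$. A simplex is *interior* if it lies in no facet of $P$.

Let $\mathrm{Aff}$ be the space of integral affine functions reduced mod 2. For a facet $F$, let $\ell_F\in\mathrm{Aff}$ be the lattice distance to $F$.

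Let $J^k$ be the vector space generated by symbols $[\sigma]$, for interior $\sigma$ with $|\sigma|=k$, subject to the relations
$$\sum_{u\in\operatorname{lk}\tau}s(u)\,[\tau u]=0. \tag{1}$$
There is one relation for each pair $(\tau,s)$ with $|\tau|=k-1$ such that either

* $\tau$ is interior and $s\in\mathrm{Aff}$ vanishes on $\tau$, or
* $\tau$ lies in exactly one facet $F$ and $s=\ell_F$.

Let $\mathbb F[K]$ be the Stanley–Reisner ring, with variables $x_v$, and put
$$\theta_s=\sum_v s(v)x_v,\qquad A=\mathbb F[K]/(\theta_s:s\in\mathrm{Aff}).$$
The rule $[\sigma]\mapsto x_\sigma=\prod_{v\in\sigma}x_v$ defines a map $J=\bigoplus_k J^k\to A$. Set
$$\mathcal H=\begin{cases}J& n\text{ odd},\\ \operatorname{im}(J\to A)& n\text{ even}.\end{cases}$$

For $w,\varepsilon\in\mathbb F^V$ define
$$w\cdot[\sigma]=\sum_{u\in\operatorname{lk}\sigma}(w+s)(u)\,[\sigma u],\qquad D_\varepsilon[\sigma]=(\varepsilon+\mathbf 1_\sigma)\cdot[\sigma], \tag{2}$$
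where $s\in\mathrm{Aff}$ agrees with $w$ on $\sigma$. Section 2 shows that these are well-defined operators on $J$ and on $\mathcal H$. We write $x_v$ for the operator given by $w=\mathbf 1_{\{v\}}$. Finally, put
$$W_K=\{w\in\mathbb F^V: w\cdot\mathcal H=0\}.$$
For $n=2$ this is the space of [BBR], written in terms of signs (Section 6).

### 1.4. Results

Consider the following condition on $P$:

> $(*)$ $n$ is odd; or $n=2$; or $n$ is even and multiplication by $\omega$ is injective on $H^{n/2-1}(\mathbb RY)$.

It holds for all curves, all even-dimensional hypersurfaces, and all projective hypersurfaces of odd degree.

**Theorem A (Haas' theorem).** *Assume $(*)$. The following are equivalent.*

1. *$\varepsilon$ is maximal.*
2. *$D_\varepsilon=0$ on $\mathcal H$.*
3. *For every inclusion-minimal interior simplex $\sigma$, the following hold in $\mathcal H$:*
$$x_v^2\cdot[\sigma]=0\ \text{ for all }v\in V,\qquad \varepsilon\cdot[\sigma]=\mathbf 1_\sigma\cdot[\sigma].$$

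*If $K$ is regular, they are also equivalent to:*

4. *Complex conjugation acts trivially on the mod 2 homology of the complex hypersurface.*

*In particular, the set of maximal sign distributions is either empty or a coset of $W_K$.*

The first equations in condition 3 involve only $K$. The second ones are affine-linear in $\varepsilon$.

To compare actions, suppose that $K$ is induced by a convex function $\lambda$. For $e\in\mathbb R^V$, let $X_e\subset\mathbb CY$ be defined by
$$\sum_{v\in V}\exp(i\pi e_v)\,t^{\lambda(v)}z^v=0,$$
with $t>0$ small and fixed. All the $X_e$ are nonsingular, so parallel transport over $\mathbb R^V$ identifies their homology with a single space $H_{\mathbb C}$. For $e\in\mathbb Z^V$, the hypersurface $X_e$ is Viro's real hypersurface with signs $\bar e=e\bmod 2$. Let $c_e$ be the involution of $H_{\mathbb C}$ induced by its real structure.

**Theorem B (action on homology).** *Let $K$ be regular and let $e,e'\in\mathbb Z^V$.*

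*(a) Assume $(*)$, and assume that $K$ carries a maximal sign distribution. Then*
$$c_e=c_{e'}\iff \bar e-\bar e'\in W_K.$$
*The implication $\Rightarrow$ does not need $(*)$.*

*(b) Suppose that $n\le3$, or that the hypersurfaces are projective of odd degree. Then, for every regular $K$, the condition $\bar e-\bar e'\in W_K$ implies that $c_e$ and $c_{e'}$ are conjugate in $GL(H_{\mathbb C})$.*

For $n=2$, Harnack's signs are maximal on every $K$. Part (a) is then the main theorem of [BBR] for patchworkings of plane tropical curves. In general, Theorem A decides by linear algebra whether $K$ carries maximal signs.

**Theorem C (the remaining polytopes).** *Let $n\ge4$ be even, with no assumption on $\omega$.*

*(a) $\varepsilon$ is maximal if and only if $D_\varepsilon=0$ on $\mathcal H$ and $H^{n/2-1}(\mathbb RY)\to H^{n/2-1}(\mathbb RX_\varepsilon)$ is injective.*

*(b) The distribution $\varepsilon$ and its restrictions to all facets $F$ are maximal if and only if $D_\varepsilon$ and all the $D_{\varepsilon|F}$ vanish on the respective modules. Such $\varepsilon$ form an affine subspace, possibly empty. If $Y=\mathbb P^n$, the same holds with any single facet in place of all facets.*

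**Theorem D.** *For every $n\ge3$ there are an even integer $d$ and a regular unimodular triangulation of the simplex $d\Delta_n$ such that the hypersurface with constant signs is disjoint from a hyperplane of $\mathbb{RP}^n$. Its Renaudineau–Shaw differential $d^{\,n-2q}$ is nonzero for every $1\le q<n/2$.*

*Hence the Renaudineau–Shaw conjecture is false for every $n\ge4$, and the real Lefschetz property can fail for every $n\ge3$.*

The conjecture holds for $n\le3$ for degree reasons, so Theorem D decides it in every dimension.

**Scope and credit.** I do not know whether the injectivity condition in Theorem C(a) follows from $D_\varepsilon=0$. Abstract graphs with involution, which [BBR] also treats, are not considered here.

The generators $[\sigma]$ and the formula for the first differential on them are Chenal's [C2], in different notation. We reprove these facts while determining all relations among the generators. The description of the higher differentials in Lemma 4 is essentially that of [C1]. Related formulas involving squares appear in [AP] and [Ma] for Calabi–Yau threefolds, and in [CC] for real toric manifolds. The image of $J$ in $A$ is modelled on Stanley's local face module [St]. Theorems A–D are the new results.

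## 2. The first page

### 2.1. Filtered complexes

We recall the construction of [RS, BLR]. For a nonempty face $F$ of $P$, let $\mathrm{Aff}_F$ be the space of affine functions mod 2 on the lattice in the affine span of $F$. Put $N_F=\mathrm{Aff}_F/\mathbb F1$.

The space $\mathbb RY$ is glued from copies $F\times\{s\}$, $s\in N_F$. Subdivide these into cells dual to $K$. This gives cells $(\sigma,F,s)$, for $\emptyset\ne\sigma\subset F$, of dimension $\dim F+1-|\sigma|$. Their boundaries are
$$\partial(\sigma,F,s)=\sum_{u\in F\cap\operatorname{lk}\sigma}(\sigma u,F,s)+\sum_G(\sigma,G,s|_G),$$
where $G$ runs over the facets of $F$ containing $\sigma$.

Let $U(\sigma,F)\subset N_F$ be the set of $s$ for which $\varepsilon+s$ is constant on $\sigma$. By unimodularity, it is an affine subspace of codimension $|\sigma|-1$. Its direction is identified with
$$\sigma_F^\perp=\{s\in\mathrm{Aff}_F:s|_\sigma=0\}.$$
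The hypersurface $\mathbb RX_\varepsilon$ consists of the cells with $s\notin U(\sigma,F)$. Write $C(X)\subset C(Y)$ for the cellular chain complexes and $C(Y,X)$ for the quotient.

Let $U$ be an affine space over $\mathbb F$ with direction $T$. Identify formal sums of points of $U$ with functions on $U$. Let $\mathfrak m^p(U)$ be the space of polynomial functions of degree at most $\dim U-p$. Then
$$\mathfrak m^p/\mathfrak m^{p+1}=\Lambda^pT,$$
where the indicator of a $p$-dimensional affine subspace corresponds to the wedge of a basis of its direction. Pushforward along an affine surjection induces $\Lambda^p$ of its linear part. Restriction to a hyperplane maps $\mathfrak m^p$ onto $\mathfrak m^{p-1}$, and induces contraction with the linear part of its equation.

Filter $C(Y)$ by the spaces $\mathfrak m^p(N_F)$, and give $C(X)$ and $C(Y,X)$ the induced filtrations.

On $C(X)$ this is the filtration of [RS]. To see this, choose affine coordinates with $U(\sigma,F)=\{a_1=\dots=a_j=0\}$, where $a_i$ records a sign change along the $i$-th edge of $\sigma$ issuing from a fixed vertex. A function vanishes on $U(\sigma,F)$ exactly when each of its square-free monomials contains one of $a_1,\dots,a_j$. So the filtration at $\sigma$ is the sum of the filtrations at its edges, which is the definition in [RS].

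We obtain three spectral sequences, with differentials $d^r:E^r_{p,q}\to E^r_{p+r,q-1}$. Their first pages form a long exact sequence, whose connecting map $\delta$ commutes with $d^1$. We use the following known result [RS, ARS, BLR]:
$$\dim E^1_{p,q}(X)=h^{p,q},\qquad \dim E^1_{p,q}(Y)=h^{p,q}(\mathbb CY). \tag{3}$$
Thus $E^1_{p,q}(X)=0$ unless $p=q$ or $p+q=n-1$. Also $E^1_{p,q}(Y)=0$ unless $p=q$, so $H_q(\mathbb RY)=E^1_{q,q}(Y)$.

By the preceding description, the graded piece of $C(Y,X)$ of index $p=k-1$ is
$$\mathcal G^k=\bigoplus_{\emptyset\neq\sigma\subset F}\Lambda^{k-|\sigma|}\sigma_F^\perp .$$
It is a double complex, independent of $\varepsilon$. One differential is the sum of the contractions $\iota_u$ by evaluation at $u$, from $(\sigma,F)$ to $(\sigma u,F)$. The other is restriction to facets.

### 2.2. The relative first page

**Lemma 1.** *We have $E^1_{p,q}(Y,X)=0$ for $p+q<n$, and $E^1_{k-1,n+1-k}(Y,X)=J^k$. Under this identification, $d^1=D_\varepsilon$.*

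*Proof.* Fix $\sigma$, and let $F_1,\dots,F_c$ be the facets containing it. Since $P$ is smooth, the $\ell_{F_i}$ are linearly independent. The faces containing $\sigma$ are the intersections $F_S=\bigcap_{i\in S}F_i$, and
$$\sigma^\perp_{F_S}=\sigma_P^\perp/\langle \ell_{F_i}:i\in S\rangle.$$
Hence the restriction complex $\bigoplus_S\Lambda^*\sigma^\perp_{F_S}$ is the tensor product of an exterior algebra with the $c$ two-term complexes $\Lambda^*(\mathbb F\ell_{F_i})\to\mathbb F$. Its homology is concentrated at $F_\emptyset=P$.

It follows that $\mathcal G^k$ is quasi-isomorphic to its subcomplex
$$\bigoplus_{\sigma\ne\emptyset}\ \ell_{F_1}\wedge\dots\wedge\ell_{F_c}\wedge\Lambda^{k-|\sigma|-c}\sigma_P^\perp ,$$
where the summand of $\sigma$ has degree $n+1-|\sigma|$. The summands with $|\sigma|>k$ vanish. For $|\sigma|=k$, the summand is $\mathbb F$ if $\sigma$ is interior and zero otherwise. For $|\sigma|=k-1$, it is $\sigma_P^\perp$ if $c=0$, it is $\mathbb F\ell_{F_1}$ if $c=1$, and it is zero otherwise. The boundaries of these last summands are exactly the relations (1). This proves the first two assertions.

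The class $[\sigma]$ lifts to any cell $(\sigma,P,s)$ with $\varepsilon+s=1$ on $\sigma$. In $C(Y,X)$, the boundary of this cell is the sum of the cells $(\sigma u,P,s)$ with $(\varepsilon+s)(u)=1$. This is formula (2). ∎

In particular, $D_\varepsilon$ is well defined on $J$ and $D_\varepsilon^2=0$. By (2),
$$D_{\varepsilon+w}=D_\varepsilon+w, \tag{4}$$
so the operator $w$ is also well defined. It depends additively on $w$. Squaring (4) gives
$$D_\varepsilon w+wD_\varepsilon=w^2. \tag{5}$$
The left side is additive in $w$, so $ww'=w'w$. Thus $J$ is a module over $\mathbb F[x_v:v\in V]$. Since $x_u\cdot[\sigma]=[\sigma u]$ for $u\in\operatorname{lk}\sigma$, it is generated by the inclusion-minimal interior simplices.

Under $J\to A$, the operator $w$ becomes multiplication by $\sum w(v)x_v$. The operator $D_\varepsilon$ becomes $\mathrm{Sq}^1+\sum\varepsilon(v)x_v$, where $\mathrm{Sq}^1$ is the derivation with $x_v\mapsto x_v^2$. So all these statements also hold for $\mathcal H$.

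### 2.3. The vanishing homology

For a face $F$, let $A_F$ be the ring $A$ of the triangulation $K|_F$. The next lemma is the standard exactness of an Ishida complex.

**Lemma 2.** *Fix $F$, and allow $\sigma=\emptyset$. The complex $\bigoplus_{\sigma\subset F}\Lambda^{k-|\sigma|}\sigma_F^\perp$, with differential $\sum\iota_u$, has homology only at $|\sigma|=k$. The rule $\sigma\mapsto x_\sigma$ identifies this homology with $A_F^k$.*

*Proof.* The map $\alpha\mapsto\alpha\otimes x_\sigma$ embeds the complex in the Koszul complex
$$\Big(\bigoplus_i\Lambda^{k-i}\mathrm{Aff}_F\otimes\mathbb F[K|_F]^i,\ \sum_u\iota_u\otimes x_u\Big).$$
Filter by the size of the support of a monomial. Summed over all $k$, the graded part with support $\sigma$ is the tensor product of $\Lambda^*\sigma_F^\perp$ with $x_\sigma$ times the Koszul complex of the variables $x_v$, $v\in\sigma$. Its homology is $\Lambda^*\sigma_F^\perp\otimes x_\sigma$. So the embedding is a quasi-isomorphism.

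By unimodularity, a basis of $\mathrm{Aff}_F$ restricts to a basis of $\mathbb F^\sigma$ on every maximal simplex $\sigma$. It therefore gives a linear system of parameters of $\mathbb F[K|_F]$. This ring is Cohen–Macaulay because $K|_F$ is a ball (see [St] for both facts). Hence the Koszul complex resolves $A_F$. ∎

**Proposition 3.** *The map $E^1_{p,q}(X)\to E^1_{p,q}(Y)$ is bijective for $p+q\le n-2$ and surjective for $p+q=n-1$. The map $\delta$ induces isomorphisms*
$$\mathcal H^k\cong\ker\big(E^1_{k-1,n-k}(X)\to E^1_{k-1,n-k}(Y)\big)$$
*that carry $D_\varepsilon$ to $d^1$.*

*Proof.* By Lemma 1 and the long exact sequence, it suffices to show that the image of
$$E^1_{k-1,n+1-k}(Y)\longrightarrow J^k \tag{6}$$
is the kernel of $J^k\to\mathcal H^k$. If $n$ is odd, the source is zero by (3), as required. Assume that $n$ is even.

Enlarge $\mathcal G^k$ to a double complex $\widehat{\mathcal G}^k$ by allowing $\sigma=\emptyset$. By Lemma 2, it is quasi-isomorphic to the complex $\bigoplus_FA_F^k$, with $A_F^k$ in degree $\dim F+1-k$. Hence $H_{n+1-k}(\widehat{\mathcal G}^k)\subset A^k$, and the inclusion $\mathcal G^k\subset\widehat{\mathcal G}^k$ induces our map $J^k\to A^k$.

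Write $\Lambda^k\mathrm{Aff}_\bullet$ and $\Lambda^kN_\bullet$ for the complexes $\bigoplus_F\Lambda^k\mathrm{Aff}_F$ and $\bigoplus_F\Lambda^kN_F$, graded by $\dim F$. The quotient $\widehat{\mathcal G}^k/\mathcal G^k$ is $\Lambda^k\mathrm{Aff}_\bullet$ shifted by one. So $\ker(J^k\to A^k)$ is the image of $H_{n+1-k}(\Lambda^k\mathrm{Aff}_\bullet)$ under the chain map
$$\psi:\ \alpha\in\Lambda^k\mathrm{Aff}_F\ \longmapsto\ \sum_{v\in V\cap F}(\iota_v\alpha)_{(v,F)}.$$

Next, consider the subdivision map $\Lambda^pN_\bullet\to\operatorname{gr}_pC(Y)$, given by $\beta\mapsto\sum_v\beta_{(v,F)}$. It is a quasi-isomorphism, because each $K|_F$ is contractible. There is also an exact sequence
$$0\to\Lambda^{k-1}N_\bullet\xrightarrow{\,1\wedge\,}\Lambda^k\mathrm{Aff}_\bullet\to\Lambda^kN_\bullet\to0 .$$
Since $n+1$ is odd, $H_{n+1-k}(\Lambda^kN_\bullet)=E^1_{k,n+1-k}(Y)=0$. So $1\wedge$ is surjective on $H_{n+1-k}$.

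Finally, $\iota_v(1\wedge\beta)=\beta$ under the identification $v_F^\perp\cong N_F$. Thus $\psi\circ(1\wedge)$ is the subdivision map followed by the projection to $\mathcal G^k$, and it induces (6). Therefore (6) and $\psi$ have the same image. ∎

## 3. Maximality

Define
$$r_k=\operatorname{rank}(D_\varepsilon:\mathcal H^k\to\mathcal H^{k+1}),\qquad \kappa_q=\dim\ker\big(H^q(\mathbb RY)\to H^q(\mathbb RX_\varepsilon)\big).$$
Dually, $\kappa_q$ is the codimension of the image of $H_q(\mathbb RX_\varepsilon)$ in $H_q(\mathbb RY)$. Let $\rho_q$ be the sum of the ranks of all differentials $d^r$, $r\ge1$, from degree $q$ to degree $q-1$ in the spectral sequence of $X$.

**Lemma 4.**

*(a) $\rho_q=\rho_{n-q}$.*

*(b) If $2q<n$, then $\rho_q=r_{n-q}+\kappa_q$. Moreover, $d^{\,n-2q}$ has rank at least $\kappa_q$ on $E_{q,q}$.*

*(c) If $q=\lceil n/2\rceil$, then $\rho_q=r_{n-q}$.*

*Proof.* (a) We have
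$$b_q(\mathbb RX_\varepsilon)=\sum_ph^{p,q}-\rho_q-\rho_{q+1},\qquad \rho_0=\rho_n=0.$$
Both $b_q$ and $\sum_ph^{p,q}$ are invariant under $q\mapsto n-1-q$, by Poincaré and Serre duality. The claim follows by induction on $q$.

(b) In degree $q$, the only possible entries have $p=q$ or $p=n-1-q\ge q$. Also, $H_q(\mathbb RY)$ has a single graded piece, at $p=q$. So the image of $H_q(\mathbb RX_\varepsilon)$ in $H_q(\mathbb RY)$ equals the image of $E^\infty_{q,q}(X)$.

Suppose first that $2q<n-1$. Differentials raise $p$, so the only ones leaving degree $q$ are $d^1$ on $E^1_{n-1-q,q}=\mathcal H^{n-q}$ and $d^{\,n-2q}$ on $E_{q,q}$. The first has rank $r_{n-q}$. No differential enters $E_{q,q}$, since all entries in degree $q+1$ have $p\ge q$. Thus
$$E^\infty_{q,q}(X)=\ker d^{\,n-2q}\subset E^1_{q,q}(X)\cong H_q(\mathbb RY),$$
and the second differential has rank $\kappa_q$.

Suppose now that $2q=n-1$. The only outgoing differential is $d^1$ on $E=E^1_{q,q}(X)$. By Proposition 3, $E/\mathcal H^{n-q}=H_q(\mathbb RY)$. Hence
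$$\kappa_q=\dim E/(\ker d^1+\mathcal H^{n-q})=\operatorname{rank}(d^1|_E)-r_{n-q}.$$

(c) If $n=2q$, the entries in degrees $q$ and $q-1$ have $p\in\{q-1,q\}$. If $n=2q-1$, those in degree $q$ have $p\in\{q-2,q\}$, and the one in degree $q-1$ has $p=q-1$. In both cases the only possible differential is $d^1$ on $\mathcal H^{n-q}$. ∎

If $n=2m+1$, the equality $\rho_m=\rho_{m+1}$ gives the key identity
$$\kappa_m=r_m-r_{m+1}. \tag{7}$$
For every $n$, the deficiency $\operatorname{def}=\frac12\big(\sum h^{p,q}-\sum b_q\big)=\sum_q\rho_q$ is
$$\operatorname{def}=2\sum_{2q<n}(r_{n-q}+\kappa_q)+r_{n/2}, \tag{8}$$
where $r_{n/2}=0$ for odd $n$.

The ring $H^*(\mathbb RY)$ is generated by the classes $\xi_F\in H^1$ dual to the toric divisors $\mathbb RY_F$ [DJ]. By Poincaré duality, we obtain:
$$\text{if }a\in H^q(\mathbb RY),\ q<n,\text{ and }a\xi_F=0\text{ for every facet }F,\text{ then }a=0. \tag{9}$$

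**Lemma 5.** *Let $m=\lceil n/2\rceil-1$, the largest integer with $2m<n$. If $\kappa_m=0$, then $\kappa_q=0$ for all $q\le m$. Consequently, $\varepsilon$ is maximal if and only if $D_\varepsilon=0$ on $\mathcal H$ and $\kappa_m=0$.*

*Proof.* The kernel of restriction to $\mathbb RX_\varepsilon$ is an ideal. By (9), if it is nonzero in degree $q<n$, then it is nonzero in degree $q+1$. This proves the first assertion.

If $D_\varepsilon=0$ and $\kappa_m=0$, then (8) gives $\operatorname{def}=0$. Conversely, if $\operatorname{def}=0$, then $d^1=0$. Hence $D_\varepsilon=0$ by Proposition 3, and $\kappa_m=0$ by (8). ∎

**Proof of Theorem A, conditions 1–3.** For $1\Leftrightarrow2$, by Lemma 5 it suffices to show that $D_\varepsilon=0$ implies $\kappa_m=0$.

* If $n$ is odd, this follows from (7).
* If $n=2$, then $m=0$. We have $\kappa_0=0$ because $\mathbb RY$ is connected and $\mathbb RX_\varepsilon$ is nonempty.
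* In the last case of $(*)$, a class $a$ vanishing on $\mathbb RX_\varepsilon$ satisfies $a\omega=0$ by the projection formula. So $\kappa_m=0$.

If $D_\varepsilon=0$, then $x_v^2=0$ on $\mathcal H$ by (5), and condition 3 follows.

Conversely, assume condition 3. Each $x_v^2$ kills a set of module generators, so it kills $\mathcal H$. By (5), $D_\varepsilon$ is then a module homomorphism. It kills the same generators, so it vanishes.

The last assertion of the theorem follows from (4). ∎

**Proof of Theorem C.** Part (a) is Lemma 5, which also gives necessity in (b).

For sufficiency, write $n=2m+2$. Each facet $F$ is a smooth polytope of odd dimension $2m+1$, and its patchwork is $\mathbb RX_\varepsilon\cap\mathbb RY_F$. If $D_{\varepsilon|F}=0$, then (7), applied to $F$, shows that
$$H^m(\mathbb RY_F)\to H^m(\mathbb RX_\varepsilon\cap\mathbb RY_F)$$
is injective. So a class $a\in H^m(\mathbb RY)$ vanishing on $\mathbb RX_\varepsilon$ also vanishes on $\mathbb RY_F$, and hence $a\xi_F=0$.

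If this holds for all $F$, then $a=0$ by (9). For $\mathbb P^n$ one facet suffices, since all the $\xi_F$ coincide. Thus $\varepsilon$ is maximal by (a). The restrictions $\varepsilon|F$ are maximal by Theorem A. ∎

## 4. The action of complex conjugation

In this section $K$ is regular. For small $t$, the monomial of the principal $A$-determinant corresponding to $K$ dominates all the others, uniformly in $e\in\mathbb R^V$ [GKZ, Chapter 10]. So all the $X_e$ are nonsingular, and they form a fibre bundle over $\mathbb R^V$.

We use Kalinin's spectral sequence ([Ka]; see [DK, Appendix A.2]). Let $c$ be a smooth involution of a closed connected manifold $Z$, with fixed set $Z^c\neq\emptyset$. There is a spectral sequence ${}^rH^*$, $r\ge1$, with the following properties.

* Its first page is $H^*(Z)$, with differential $1+c^*$. The $r$-th differential has degree $1-r$.
* On each page, ${}^rH^j$ is dual to ${}^rH^{\dim Z-j}$.
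* It converges to an increasing filtration $\Phi_j$ of the total cohomology $H^*(Z^c)$, with ${}^\infty H^j=\Phi_j/\Phi_{j-1}$.
* Restricting an equivariant class in $H^j_{\mathbb Z/2}(Z)$ to $H^*_{\mathbb Z/2}(Z^c)=H^*(Z^c)[\eta]$ and setting $\eta=1$ gives an element of $\Phi_j$.

**Lemma 6.** *For $e\in\mathbb Z^V$ and $\varepsilon=\bar e$,*
$$\operatorname{def}-2\sum_{2q\le n-2}\kappa_q\ \le\ \operatorname{rank}(1+c_e)\ \le\ \operatorname{def}.$$

*Proof.* Take $Z=X_e$, which has real dimension $2n-2$. Then $\operatorname{def}=\operatorname{rank}(1+c_e)+R$, where $R\ge0$ is the total rank of the differentials with $r\ge2$. Each of these has its source or its target outside degree $n-1$. By duality,
$$R\le\sum_{j\ne n-1}\big(b_j(X_e)-\dim{}^\infty H^j\big)=2\Big(\sum_{j\le n-2}b_j(X_e)-\dim\Phi_{n-2}\Big).$$
By the Lefschetz theorem and (3),
$$\sum_{j\le n-2}b_j(X_e)=\sum_{2q\le n-2}b_q(\mathbb RY).$$

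On $\mathbb RY$, the line bundle of a toric divisor $Y_F$ splits into its real and imaginary parts. Its equivariant mod 2 Euler class therefore restricts to $\xi_F(\xi_F+\eta)$. At $\eta=1$ this is the total Steenrod square $\mathrm{Sq}(\xi_F)$.

Taking products, we see that $\Phi_{n-2}$ contains $\mathrm{Sq}(a|_{\mathbb RX_\varepsilon})$ for all $a\in H^q(\mathbb RY)$ with $2q\le n-2$. The total square is injective, so
$$\dim\Phi_{n-2}\ge\sum_{2q\le n-2}\big(b_q(\mathbb RY)-\kappa_q\big).$$
Therefore $R\le2\sum_{2q\le n-2}\kappa_q$. ∎

**Proposition 7.** *Without assuming $(*)$, we have*
$$\bar e\text{ is maximal}\ \Longrightarrow\ c_e=\mathrm{id}\ \Longrightarrow\ D_{\bar e}=0\text{ on }\mathcal H.$$

*Proof.* The first implication follows from the upper bound in Lemma 6.

Suppose that $c_e=\mathrm{id}$. Comparing the lower bound with (8) gives $r_k=0$ for all $k\ge n/2$.

If $n=2m+1$, the same comparison also gives $\kappa_m=0$. By Lemma 5 and (8), we get $\operatorname{def}=0$, and so $D_{\bar e}=0$.

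If $n$ is even, then $\mathcal H^k=E^1_{k-1,n-k}(X)$ for all $k$. Chenal's Poincaré duality theorem [C1] says that $d^1$ has the same rank on $E^1_{p,q}$ and on $E^1_{n-2-p,n-q}$. Thus $r_k=r_{n-k}$, and all the $r_k$ vanish. ∎

This completes the proof of Theorem A.

**Proof of Theorem B.** (a) For $w\in\mathbb Z^V$, the equality $X_e=X_{e+2w}$ defines a monodromy automorphism $\mu_w$ of $H_{\mathbb C}$. It is independent of $e$, and $\mu_{w+w'}=\mu_w\mu_{w'}$.

Conjugation maps $X_e$ to $X_{-e}$, continuously in $e$. It therefore induces the same automorphism $c_0$ of $H_{\mathbb C}$ for all $e\in\mathbb R^V$. For integral $e$, the real structure of $X_e$ is this map followed by the equality $X_{-e}=X_{-e+2e}$. Hence
$$c_e=\mu_e\,c_0.$$

Choose $e_0\in\mathbb Z^V$ with $\bar e_0$ maximal. Then $c_{e_0}=\mathrm{id}$ and $D_{\bar e_0}=0$. Put $w=e-e'$. We have
$$c_e=c_{e'}\iff\mu_w=\mathrm{id}\iff c_{e_0+w}=\mathrm{id}.$$
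By Proposition 7, the last condition implies $D_{\bar e_0+\bar w}=0$. Under $(*)$, the converse holds by Theorem A. By (4), the condition $D_{\bar e_0+\bar w}=0$ means exactly that $\bar w\in W_K$.

(b) In both cases $\kappa_q=0$ for $2q\le n-2$. So $\operatorname{rank}(1+c_e)=\operatorname{def}$ by Lemma 6. By (7) and (8), this number depends only on $D_{\bar e}$, and hence only on $\bar e$ modulo $W_K$. An involution $c$ of a finite-dimensional $\mathbb F$-vector space is determined up to conjugacy by the rank of $1+c$. ∎

## 5. Proof of Theorem D

We use the theorem of Knudsen, Mumford and Waterman [KKMS, Chapter III, Theorem 4.1] in the following form.

> If $S$ is a subdivision of a lattice polytope into lattice polytopes, then some dilation $\nu S$ has a unimodular triangulation $K$ that refines it and is projective over it.

Here "projective" means that there is a continuous function whose restriction to each cell of $\nu S$ is convex, with the simplices of $K$ as its domains of linearity.

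Write $\Delta_n=\{y\in\mathbb R_{\ge0}^{n+1}:\sum y_i=1\}$. Cut it by all the hyperplanes
$$\sum_{i\in I}y_i=\tfrac12,\qquad \emptyset\ne I\subsetneq\{0,\dots,n\}.$$
The resulting rational subdivision $S$ consists of the domains of linearity of the convex function
$$g(y)=\sum_I\Big|\sum_{i\in I}y_i-\sum_{i\notin I}y_i\Big|.$$
Dilate by an even integer to make $S$ integral, and apply the theorem. We obtain an even $d$ and a unimodular triangulation $K$ of $d\Delta_n$ refining $dS$. Adding a large multiple of $g$ to the function provided by the theorem shows that $K$ is regular.

Take $\varepsilon=0$, and use the usual patchworking model
$$\mathbb{RP}^n=\Big\{u\in\mathbb R^{n+1}:\sum|u_i|=d\Big\}\Big/\pm1,\qquad y_i=|u_i|.$$
Consider the copy of $d\Delta_n$ in which the negative coordinates are those indexed by $I$. In this copy, the vertex $y$ has sign $\sum_{i\in I}y_i\bmod2$.

The projective hyperplane $\Pi=\{\sum u_i=0\}$ meets this copy in the set $\{\sum_{i\in I}y_i=d/2\}$. By construction, this set is a subcomplex of $K$. All its vertices have the same sign, namely $d/2\bmod 2$.

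The patchworked hypersurface meets only those simplices on which the sign is nonconstant. Hence
$$\mathbb RX_0\subset\mathbb{RP}^n\setminus\Pi\cong\mathbb R^n.$$
It follows that $\kappa_q=1$ for $1\le q\le n$. So the real Lefschetz property fails for $n\ge3$. By Lemma 4(b), $d^{\,n-2q}\ne0$ for $1\le q<n/2$. For $n\ge4$, the nonzero differential $d^{\,n-2}$ lies on the second page or a later one. ∎

## 6. Comparison with the theorem for curves

Let $n=2$. We check that $W_K$ is the space of [BBR].

The ideal $I\subset\mathbb F[K]$ generated by the interior simplices is the canonical module of $\mathbb F[K]$ [St, Section II.7]. Put $\bar I=I/(\theta_s:s\in\mathrm{Aff})I$. Multiplication gives a perfect pairing
$$A^2\times\bar I^{\,1}\longrightarrow\bar I^{\,3}\xrightarrow{\ \int\ }\mathbb F,$$
where $\int x_\sigma=1$ for every triangle $\sigma$. Both $\mathcal H^1$ and $\bar I^{\,1}$ are spanned by the interior vertices, and $\mathcal H^3=0$ by Proposition 3. Hence
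$$w\in W_K\iff \int w\,x_vx_{v'}=0\quad\text{for all interior vertices }v,v'.$$

Let $\tau$ be an interior edge. Subtracting an affine function from $w$ shows that $\int w\,x_\tau=1$ exactly when $w$ is not affine on the four vertices of the two triangles containing $\tau$. Equivalently, adding $w$ to a sign distribution changes the twist of the dual edge. Let $T(w)$ be the set of these dual edges.

Let $\alpha_v$ be the cycle of the dual graph $\Gamma$ surrounding the interior vertex $v$. Then
$$\int w\,x_vx_{v'}=|T(w)\cap\alpha_v\cap\alpha_{v'}|\pmod 2.$$
For $v\ne v'$ this is the preceding observation. For $v=v'$ it follows from the relation $x_v^2=\sum_{u\in\operatorname{lk}v}x_ux_v$ in $\bar I$.

The $\alpha_v$ form a basis of $H_1(\Gamma)$. So $w\in W_K$ if and only if $|T(w)\cap\alpha\cap\beta|$ is even for all cycles $\alpha,\beta$. This is the defining condition of $W_{(\Gamma,\mathrm{Id})}$ in [BBR].
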